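# Yudovich solutions and vortex patches for the compressible Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local existence, uniqueness and stability for the two-dimensional barotropic Euler equations with merely bounded vorticity. The density and the potential part of the velocity are taken in $H^s$, $s>11/6$. Vortex patches with $C^{1,\alpha}$ boundary keep that regularity on the same time interval. In three dimensions we obtain existence and uniqueness for $C^\alpha$ vorticity, $\alpha>1/6$. For $H^{3/2+}$ vorticity we lower the regularity required of density and velocity from $H^{5/2}$ to $H^{13/6+}$. The proofs use the fact that particle paths are time-like for the sound cone.

## 1. Introduction

Let the pressure $p\in C^\infty(0,\infty)$ satisfy $p'>0$. The enthalpy $h=\int_1^\rho p'(r)\,dr/r$ ranges over an open interval $J$. We regard $\gamma=p'(\rho)$ as a function of $h$. The Euler equations for $U=(h,u)$ on $\mathbb R^d$, $d=2,3$, are
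$$Dh+\gamma\operatorname{div}u=0,\qquad Du+\nabla h=0,\qquad D=\partial_t+u\cdot\nabla .\tag{1}$$
The vorticity $\omega=\operatorname{curl}u$ satisfies $D(\omega/\rho)=0$ if $d=2$, and $D(\omega/\rho)=(\omega/\rho)\cdot\nabla u$ if $d=3$.

For planar incompressible flow, Yudovich [Y] proved existence and uniqueness for bounded vorticity. Chemin [C] and Bertozzi–Constantin [BeC] proved that patch boundaries stay $C^{1,\alpha}$. To my knowledge, neither theorem has had a counterpart for (1), even for short times. The difficulty is that the velocity need not be Lipschitz, while it is a coefficient of the quasilinear wave equation for sound.

### Previous results

The classical theory [M] requires $U\in H^s$ with $s>d/2+1$. For irrotational flow, Smith–Tataru [ST] reach $s>7/4$ for $d=2$ and $s>2$ for $d=3$. The best results with vorticity build on the wave–transport formulation of Luk–Speck [LS].

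* For $d=2$, Zhang [Z] assumes $U\in H^{7/4+}$, $\omega/\rho\in H^{3/2}$ and $\nabla(\omega/\rho)\in L^8$. In particular, $\omega\in C^{3/4}$.
* For $d=3$, Wang [W] assumes $U\in H^{2+}$ and $\omega\in H^{2+}$; see also [DLMS]. Andersson–Zhang [AZ] allow $(U,\omega)\in H^{2+}\times H^2$ or $H^{5/2}\times H^{3/2+}$. Wang conjectured that $H^{2+}\times H^{3/2+}$ suffices.

Dutrifoy–Hmidi [DH] obtain incompressible Yudovich solutions as low Mach number limits from regularized data. The theory of gradient waves [S] allows jumps of $\nabla U$, but for piecewise very regular, compatible data.

### New results

Write $u_0=v_0+w_0$ with $\operatorname{div}v_0=0$ and $\operatorname{curl}w_0=0$. We assume that $h_0$ takes values in a compact interval $J_0\subset J$, and that
$$\|(h_0,w_0)\|_{H^s}+\|v_0\|_{L^\infty}+\|\nabla v_0\|_{L^2}+\|\omega_0\|_{\mathcal V}<R .\tag{2}$$
The space $\mathcal V$ is specified below, and $R$ is arbitrary. In the plane, $v_0$ may be the Biot–Savart field of any $\omega_0\in L^1\cap L^\infty$. At later times we put
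$$w=w_0+\nabla\Delta^{-1}\operatorname{div}(u-u_0),\qquad v=u-w .$$

An *entropy solution* is a bounded weak solution of the conservation laws for mass and momentum, with density bounded away from zero, that satisfies the local energy inequality. The initial data are included in these weak formulations.

**Theorem 1 (bounded vorticity).** Let $d=2$, $11/6<s'<s<2$ and $\mathcal V=L^2\cap L^\infty$. There is $T=T(R,J_0,s,s',p)>0$ such that, for all data satisfying (2), system (1) has an entropy solution with $U-U_0\in \mathrm{Lip}([0,T];L^2)$ and
$$(h,w)\in C([0,T];H^{s'}),\qquad \omega\in L^\infty(0,T;\mathcal V),\qquad (\nabla h,\nabla w)\in L^4(0,T;L^\infty).$$
It is unique among all entropy solutions with these data. There are $C,\vartheta>0$ such that two such solutions with $\|U_0-U_0'\|_{L^2}\le1$ satisfy
$$\sup_{t\le T}\|U-U'\|_{L^2}\le C\|U_0-U_0'\|_{L^2}^\vartheta .$$

**Theorem 2 (vortex patches).** In Theorem 1, suppose that $\omega_0=f_0\mathbf 1_{\mathcal O_0}$, where $\mathcal O_0$ is a bounded $C^{1,\alpha}$ domain, $f_0\in C^\alpha(\overline{\mathcal O_0})$ and $0<\alpha\le s-1$. Then, on the whole interval $[0,T]$ of Theorem 1,
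$$\nabla v\in L^\infty_{t,x},\qquad (h,w)\in C_tH^s,\qquad \omega(t)=f(t)\mathbf 1_{\mathcal O_t}.$$
Here $\mathcal O_t$ is the image of $\mathcal O_0$ under the flow. Uniformly in $t$, it is a $C^{1,\alpha}$ domain and $f(t)\in C^\alpha$.

**Theorem 3 (three dimensions).** Let $d=3$, $13/6<s<5/2$ and $\mathcal V=L^2\cap B^\alpha_{m,\infty}$, where $m\le\infty$ and $\max(s-2,3/m)<\alpha\le2/3$. Then the conclusions of Theorem 1 hold with $s'=s$ and with $L^2_tL^\infty_x$ in place of $L^4_tL^\infty_x$. The time $T$ also depends on $\alpha$ and $m$.

Taking $m=\infty$ covers $C^\alpha$ vorticity for every $\alpha>1/6$.

**Corollary 4.** Let $d=3$, $13/6<s<5/2$ and $3/2<\sigma<s$. Suppose that $U_0\in H^s$, that $h_0$ takes values in $J_0$, and that $\omega_0\in H^\sigma$. Then there is a unique local solution with $U\in C_tH^s$ and $\omega\in L^\infty_tH^\sigma$.

These results have the following limits. They concern barotropic flow. The acoustic exponents exceed the irrotational ones by $1/12$ and $1/6$, so Wang's conjecture remains open for $2<s\le13/6$. Theorem 1 allows an arbitrarily small loss $s-s'$, although the other results have none. We do not prove continuous dependence in the top norm.

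### The idea

Houamed [H] closes a Yudovich estimate for the Euler–Maxwell system by observing that the phase of a wave is non-stationary along a sub-luminal particle path. A wave is therefore better behaved along trajectories than its Eulerian norms suggest.

For sound, every particle path is time-like, since the symbol of $D$ has modulus $\sqrt\gamma\,|\xi|$ on the sound cone. The Fourier argument of [H] needs constant coefficients. We use the same non-stationarity through material derivatives, in two ways.

1. We measure the regularity of sound by $D$ instead of $\nabla$. This is equivalent for waves, but does not differentiate the vorticity. The resulting unknowns solve a system whose sources contain no derivative of $\omega$ (Lemma 5).
2. The acoustic strain $\nabla w$ is, to leading order, the material derivative of a smoother quantity. Integrating it along trajectories propagates Hölder norms that our Eulerian estimates cannot reach (Lemma 10).

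Material derivatives are also used to build energies in free-boundary problems, for example in [IT]. A related splitting of the velocity appears in [W].

## 2. The material variables

Write $\|\cdot\|_r$ for the spatial $L^r$ norm. Let $S_k$, $k\ge0$, be the usual smooth Fourier cutoffs, equal to $1$ for $|\xi|\le2^k$ and to $0$ for $|\xi|\ge2^{k+1}$. Put $P_0=S_0$, $P_k=S_k-S_{k-1}$ and $f_k=P_kf$. A literal subscript $0$ on a function always denotes initial data. When $k$ is fixed, put
$$g^{\rm lo}=S_{\max(k-5,0)}g,\qquad g^{\rm hi}=g-g^{\rm lo}.$$
We use the standard Bernstein, product and composition estimates [BCD, Ch. 2]. Repeated component indices are summed. Set
$$\theta=\operatorname{div}u,\quad a=\nabla h,\quad \phi=\gamma\theta,\quad \ell=\log\rho,\quad W=(\nabla u,a),$$
$$\mathcal S(t)=1+\|a\|_\infty+\|\nabla w\|_\infty .$$
A *cubic term* is a sum of products of three components of $W$ and a smooth function of $h$. We also use the null forms
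$$Q_{ij}(g,f)=\partial_ig\,\partial_jf-\partial_jg\,\partial_if=\partial_i(g\,\partial_jf)-\partial_j(g\,\partial_if).\tag{3}$$

All a priori estimates concern *smooth solutions*, meaning that $h,w,\nabla v\in H^\infty$ and $v\in L^\infty$. Define $Y=(\psi,b)$ by
$$\psi=\Delta h+\partial_iu^j\partial_ju^i-\theta^2,\qquad b^i=\partial_i\phi+\partial_iu^j\,a^j .\tag{4}$$
The next proof shows that $\psi=-\rho D^2(1/\rho)$ and $b=D^2u$.

**Lemma 5.** Let $\Pi=\frac12|a|^2+(\frac32+\gamma')\gamma\theta^2$. Modulo cubic terms,
$$\begin{aligned}\partial_t\psi+\operatorname{div}(u\psi)+\operatorname{div}b&\equiv-3Q_{ij}(u^j,a^i),\\ \partial_tb^i+\operatorname{div}(ub^i)+\partial_i(\gamma\psi)&\equiv-2Q_{ij}(u^j,\phi)-\partial_i\Pi .\end{aligned}\tag{5}$$

*Proof.* From (1) and $D\partial_i=\partial_iD-\partial_iu^j\partial_j$ we get the exact identities
$$D\partial_iu^j=-\partial_ia^j-\partial_iu^n\partial_nu^j,\qquad Da=-b,$$
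$$D\theta=-\psi-\theta^2,\qquad D\phi=-\gamma\psi-(1+\gamma')\gamma\theta^2 .$$
Hence
$$D\Delta h=-\operatorname{div}b-\partial_iu^j\partial_ja^i,\qquad D(\partial_iu^j\partial_ju^i-\theta^2)\equiv-2\partial_iu^j\partial_ja^i+2\theta\operatorname{div}a .$$
Adding these and $\theta\psi\equiv\theta\operatorname{div}a$ gives the first equation. Similarly,
$$Db^i\equiv\partial_iD\phi-2\partial_iu^j\partial_j\phi-\tfrac12\partial_i|a|^2 .$$
Add $\theta b^i\equiv\theta\partial_i\phi\equiv2\theta\partial_i\phi-\frac12\partial_i(\gamma\theta^2)$ to obtain the second. ∎

In two dimensions $Y$ has negative Sobolev regularity. The divergence structure in (3) and (5) will control the interactions of two high frequencies.

## 3. Energy estimates

Put $s_d=(2d+7)/6$, so that $s_2=11/6$ and $s_3=13/6$. If $d=3$, put $s'=s$. Fix a compact interval $J_1\subset J$ containing $J_0$ in its interior. In Sections 3 and 4 we assume that, on $[0,T']$ with $T'\le1$,
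$$h\in J_1,\quad \|(h,w)\|_{H^{s_d}}\le R+1,\quad \|u-u_0\|_2\le1,\quad \|\omega\|_{\mathcal V}\le R_1,\quad \int_0^{T'}\mathcal S\le1.\tag{B}$$
The number $R_1>R$ is chosen in Section 6. Constants may depend on $R,R_1,J_1,p$ and the exponents, but not on $T'$.

Let $Z=(Y,\nabla a,\nabla\phi)$. For $\beta\in[s'-2,s-2]$ let $N_\beta=1+\|(h,w)\|_{H^{\beta+2}}$. All estimates are uniform in this range of $\beta$.

**Lemma 6.**

(a) We have $\|u\|_\infty+\|h\|_{C^{2/3}}+\|W\|_{L^2\cap L^9}\lesssim1$ and $|\partial_tU|\lesssim|W|$. Also $\|W\|_r\lesssim_r\mathcal S$ for $2\le r<\infty$.

(b) There is $\bar\beta>s-2$ such that $\|W\otimes W\|_{H^{\bar\beta}}\lesssim1$ and cubic terms are $O(\mathcal S)$ in $H^{\bar\beta}$.

(c) We have $N_\beta\approx1+\|Y\|_{H^\beta}\approx1+\|Z\|_{H^\beta}$, and
$$\|Z_k\|_2\lesssim\|Y_k\|_2+2^{-k\bar\beta},\qquad \|S_kZ\|_\infty\lesssim2^k\mathcal S .$$

*Proof.* (a) Use (1), the embeddings $H^{s_d}\subset C^{2/3}$ and $H^{s_d-1}\subset L^9$, and the bound $\|\nabla v\|_r\lesssim_r\|\omega\|_r$. For the velocity, use $\|u-u_0\|_\infty\lesssim\|u-u_0\|_2+\|\nabla(u-u_0)\|_9$.

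(b) For $d=2$, take $\bar\beta=0$ and use (a). For $d=3$, let $\delta_yf=f(\cdot+y)-f$ with $|y|\le1$. Then
$$\|\delta_y\nabla v\|_m\lesssim|y|^\alpha,\qquad \|\delta_y(\nabla w,a)\|_3\lesssim|y|^{1/2}.$$
Define $m^*$ by $1/m+1/m^*=1/2$. Since $m>9/2$, $W$ is bounded in $L^{m^*}\cap L^6$. Therefore
$$\|\delta_y(W\otimes W)\|_2\lesssim|y|^{\min(\alpha,1/2)}.$$
Cubic terms obey the same bound with an extra factor $1+\|W\|_\infty\lesssim\mathcal S$, because $h\in C^{2/3}$. Choose $s-2<\bar\beta<\min(\alpha,1/2)$.

(c) By (4), $Y-(\Delta h,\nabla\phi)$ is quadratic in $W$, so (b) applies to it. Smooth functions of $h$ are multipliers on $H^{\beta+1}$, because $0\le\beta+1\le s_d$ and $s_d>d/2$. Thus
$$\|\phi\|_{H^{\beta+1}}\approx\|\theta\|_{H^{\beta+1}}\approx\|\nabla w\|_{H^{\beta+1}}.$$
This gives all but the last bound. For that one, use also $\|S_k(W\otimes W)\|_\infty\lesssim2^{2kd/9}\|W\|_9^2$. ∎

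Define
$$L(\psi,b)=(D\psi+\operatorname{div}b,\ Db+\gamma\nabla\psi),\qquad \Lambda_k=\|\nabla v^{\rm lo}\|_\infty,\qquad z_k=\sum_{|l-k|\le5}\|Z_l\|_2 .$$
The symbol $c_k=c_k(t)$ denotes a nonnegative sequence with $\sum c_k^2\le1$.

**Lemma 7.** $\ \|LY_k\|_2\lesssim\mathcal SN_\beta2^{-k\beta}c_k+\Lambda_kz_k$.

*Proof.* Apply $P_k$ to (5). The cubic terms are covered by Lemma 6(b). Since $\beta+1>0$, the product estimate gives $\|\Pi\|_{H^{\beta+1}}\lesssim\mathcal SN_\beta$. The remaining terms have the form
$$P_k\partial_j(gY)-g\,\partial_jY_k\qquad\text{or}\qquad P_kQ_{ij}(g,f),$$
where $g$ is $\gamma$ or a component of $u$, and $f$ is $\phi$ or a component of $a$.

Split $g=g^{\rm lo}+g^{\rm hi}$. By frequency localization and the mean value bound for the kernel of $[P_k\partial_j,g^{\rm lo}]$, the low part contributes at most
$$C\|\nabla g^{\rm lo}\|_\infty z_k\lesssim(\mathcal S+\Lambda_k)z_k.$$
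For $l\ge1$ we have $\|v_l\|_\infty\lesssim2^{-l}\|\omega\|_\infty$, so $\|g_l\|_\infty\lesssim2^{-l}\mathcal S$. Using the divergence form in (3), the high part contributes at most a constant times
$$\mathcal Sz_k+2^k\sum_{l>\max(k-5,0)}\|g_l\,S_{l+6}Z\|_2 .$$
Now $z_k\lesssim N_\beta2^{-k\beta}c_k$ and $1+\beta>0$. By Young's inequality for sequences, it suffices to prove
$$\|g_l\,S_{l+6}Z\|_2\lesssim\mathcal SN_\beta2^{-l(1+\beta)}c_l\qquad(l\ge1).$$

If $d=2$, then $\beta\le s-2<0$, so $\|S_{l+6}Z\|_2\lesssim N_\beta2^{-l\beta}c_l$. Combine this with the bound on $\|g_l\|_\infty$.

If $d=3$, split $u=v+w$. For $g=\gamma$ or $g=w^j$, use
$$\|g_l\|_2\lesssim N_\beta2^{-l(\beta+2)}c_l,\qquad \|S_{l+6}Z\|_\infty\lesssim2^l\mathcal S.$$
For $g=v^j$, Bernstein's inequality gives
$$\|v_l\|_m\|S_{l+6}Z\|_{m^*}\lesssim2^{-l(1+\alpha)}(1+l)\,2^{l\max(3/m-\beta,0)}N_\beta .$$
This suffices because $\alpha>\max(\beta,3/m)$. ∎

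**Proposition 8.**

(i) Suppose that $\|\nabla v\|_\infty\le K$ on $[0,T']$, as is automatic for $d=3$. Then
$$\sup_t\|(h,w)\|_{H^s}+\sum_k2^{2k(s-2)}\sup_t\|Z_k\|_2^2\le C_K.\tag{6}$$

(ii) There is $T_1>0$ such that, in either dimension, $T'\le T_1$ implies $\sup_t\|(h,w)\|_{H^{s'}}\lesssim1$ and
$$\mathcal N_k:=\|Y_k\|_{L^\infty L^2}+\|LY_k\|_{L^1L^2}\lesssim(1+k)2^{-k(s'-2)}.\tag{7}$$

*Proof.* Let $e_k^2=\int(\gamma\psi_k^2+|b_k|^2)\,dx$. Since $|\theta|+|D\gamma|+|\nabla\gamma|\lesssim\mathcal S$, integration by parts gives
$$\tfrac d{dt}e_k^2\lesssim\mathcal Se_k^2+e_k\|LY_k\|_2.\tag{8}$$
As in [BC1, CL], we let the exponent decrease in time. Put
$$\beta(t)=s-2-\kappa t,\qquad \mathcal E=1+\sum_k2^{2k\beta(t)}e_k^2\approx N_{\beta(t)}^2.$$
As long as $\beta(t)\ge s'-2$, Lemma 7 gives
$$\mathcal E'\le C\mathcal S\mathcal E+C\sum_k\Lambda_k2^{2k\beta}e_kz_k-2\kappa\log2\sum_kk\,2^{2k\beta}e_k^2 .$$

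In case (i), $\Lambda_k\lesssim K$. Take $\kappa=0$. Gronwall's lemma bounds $\mathcal E$. By (8), $\sup_te_k\lesssim e_k(0)+\|LY_k\|_{L^1L^2}$. Lemma 7, Minkowski's inequality and Lemma 6(c) now give (6).

For $d=2$ we always have $\Lambda_k\lesssim\|\omega\|_2+k\|\omega\|_\infty\lesssim1+k$. Also $z_k\lesssim1+\sum_{|l-k|\le5}e_l$, and $\sum(1+k)2^{2k\beta}\lesssim1$. Hence the middle term is at most
$$C\mathcal E+C_1\sum_kk\,2^{2k\beta}e_k^2,$$
with $C_1$ independent of $\kappa$. Choose $2\kappa\log2=C_1$ and $T_1=(s-s')/\kappa$, and apply Gronwall's lemma.

In both dimensions, (7) follows from Lemma 7 with $\beta=s'-2$. ∎

## 4. The Strichartz bound

We use the following form of Tataru's theorem [T].

> Let $|I|\le1$, and let $\mathsf g^{\mu\nu}\partial_\mu\partial_\nu$ be a wave operator on $I\times\mathbb R^d$ with bounded coefficients, uniformly hyperbolic with respect to $t$. Assume
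> $$\|\nabla_{t,x}\mathsf g\|_{L^1L^\infty}+|I|\,\|\nabla^2_{t,x}\mathsf g\|_{L^1L^\infty}\lesssim1 .$$
> If $2/q+(d-1)/\bar q=(d-1)/2$, with $q>2$ and $2\le\bar q<\infty$, then for $k\ge1$
> $$\|P_ky\|_{L^qL^{\bar q}}\lesssim2^{k(\frac d2-\frac d{\bar q}-\frac1q-1)}\big(\|\nabla_{t,x}y\|_{L^\infty L^2}+\|\mathsf g^{\mu\nu}\partial_\mu\partial_\nu y\|_{L^1L^2}\big).$$

Let $q_d=4/(d-1)$.

**Proposition 9.** If (B) holds and $T'\le T_1$, then $\|\mathcal S\|_{L^{q_d}(0,T')}\lesssim1$.

*Proof.* We smooth the coefficients and subdivide time, following [BC2, T]. Fix $k\ge1$ and a small $\delta>0$. Put $\lambda=2^k$ and $\nu=\lambda^{2/3}$.

*Step 1: smoothing.* Let $g=(u,\gamma)$. Lemma 6(a) gives $\|\nabla_{t,x}g\|_{L^1L^{d/\delta}}\lesssim1$. Extend $g$ evenly and $2T'$-periodically in time. Let $\tilde g=(\tilde u,\tilde\gamma)$ be its space-time mollification at scale $\nu^{-1}$, using a nonnegative Schwartz kernel with spectrum in the unit ball. Then $\tilde g$ is bounded and $\tilde\gamma\gtrsim1$. Young's inequality gives the following bounds in $L^1(0,T';L^\infty)$:
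$$\nabla_{t,x}\tilde g=O(\lambda^\delta),\qquad |\nabla^2_{t,x}\tilde g|+|\nabla_{t,x}\tilde g|^2=O(\nu\lambda^\delta),\qquad g-\tilde g=O(\nu^{-1}\lambda^\delta).$$
For the square we used $|\nabla_{t,x}\tilde g|\lesssim\nu$. The last bound follows by summing the differences of mollifications at consecutive dyadic scales.

Let $\tilde D,\tilde L$ be the operators with these coefficients, and put $(F^1,F^2)=\tilde LY_k$. This function has spatial spectrum in $|\xi|\lesssim\lambda$, and
$$\|\tilde LY_k\|_{L^1L^2}\lesssim\lambda^{1/3+\delta}\mathcal N_k .$$

*Step 2: subdivision.* Let $n=\lambda^{1/3+\delta}$. Divide $[0,T']$ into $O(n)$ intervals $I$, each carrying at most a fraction $1/n$ of the integral of each of the functions
$$1,\qquad \|\nabla_{t,x}\tilde g\|_\infty,\qquad \|\nabla_{t,x}^2\tilde g\|_\infty+\|\nabla_{t,x}\tilde g\|_\infty^2,\qquad \|\tilde LY_k\|_2.$$
On each $I$ we have $\|\tilde LY_k\|_{L^1(I)L^2}\lesssim\mathcal N_k$. Since $n^{-2}\nu\lambda^\delta\le1$, the energy estimate and Tataru's theorem apply uniformly to $\tilde D^2-\tilde\gamma\Delta$ on $I$. The first-order coefficients of this operator are bounded in $L^1(I)L^\infty$.

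Fix $q>q_d$. Suppose that $y$ has spectrum in $|\xi|\approx\lambda$ and that
$$\tilde Dy=y'+F,\qquad \tilde Dy'=\tilde\gamma\Delta y+F'.$$
Duhamel's formula for this system and Bernstein's inequality give
$$\|y\|_{L^q(I)L^\infty}\lesssim\lambda^{\frac d2-\frac1q-1}\big(\|(\nabla y,y')\|_{L^\infty L^2}+\|(\nabla F,F')\|_{L^1(I)L^2}\big).\tag{9}$$

*Step 3: application to $Y_k$.* Put $\chi=-\operatorname{div}b_k$. Then
$$\tilde D\psi_k=\chi+F^1,\qquad \tilde D\chi=\tilde\gamma\Delta\psi_k+F^3,\qquad \tilde D(\tilde\gamma\Delta\psi_k)=\tilde\gamma\Delta\chi+F^4,$$
where
$$F^3=\nabla\tilde\gamma\cdot\nabla\psi_k+\partial_i\tilde u^j\partial_jb^i_k-\operatorname{div}F^2,$$
$$F^4=\tilde\gamma\Delta F^1+(\tilde D\tilde\gamma)\Delta\psi_k+\tilde\gamma[\tilde D,\Delta]\psi_k .$$
All these terms have spectrum in $|\xi|\lesssim\lambda$. By Bernstein's inequality, $F^3=O(\lambda\mathcal N_k)$ and $F^4=O(\lambda^2\mathcal N_k)$ in $L^1(I)L^2$.

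Apply (9) to the pairs $(\psi_k,\chi)$ and $\lambda^{-1}(\chi,\tilde\gamma\Delta\psi_k)$. Summing over the intervals costs $n^{1/q}$, so the total power of $\lambda$ is $\frac d2-\frac2{3q}+\frac\delta q$. This tends to $s_d-1$ as $q\downarrow q_d$ and $\delta\downarrow0$. Thus, for every $\varepsilon>0$,
$$\|\psi_k\|_{L^{q_d}L^\infty}+2^{-k}\|\operatorname{div}b_k\|_{L^{q_d}L^\infty}\lesssim_\varepsilon2^{k(s_d-1+\varepsilon)}\mathcal N_k .$$

*Step 4: conclusion.* Recover $\Delta h$ and $\Delta\phi$ from (4). Using (7) and $\|P_k(W\otimes W)\|_\infty\lesssim2^{2k/3}$, we get
$$\|(a_k,\phi_k)\|_{L^{q_d}L^\infty}\lesssim(1+k)2^{k(s_d-s'+\varepsilon)}+2^{-k/3}.$$
The lowest block is controlled by the $L^2$ norm. Since $s'>s_d$, the pair $(a,\phi)$ is bounded in $L^{q_d}C^{\varepsilon'}$ for some small $\varepsilon'>0$. The same then holds for $\theta=\phi/\gamma$. As $\theta$ is bounded in $L^2$, it also holds for $\nabla w=\nabla^2\Delta^{-1}\theta$. ∎

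## 5. Sound waves along particle paths

Section 4 gives fewer than $s-s_d$ Hölder derivatives of $\nabla w$. This is too little for Theorems 2 and 3. The next lemma replaces Houamed's trace estimate. It requires Hölder regularity of the density, but none of $\nabla w$.

**Lemma 10.** Let $B=B^\alpha_{m,\infty}$ with $d/m<\alpha<1$. Consider a smooth solution with $\|\ell\|_B\le K$ on $[0,t]$. Suppose that
$$DX=\mathsf M(\nabla w)X+G,$$
where $\mathsf M$ is a fixed linear map on matrices. Put $A=\|\nabla u\|_\infty+\|\nabla w\|_\infty$. Then
$$\|X(t)\|_B\le C\Big(\|X(0)\|_B+\sup_{[0,t]}\|X\|_{L^m\cap L^\infty}+\int_0^t\big(A\|X\|_B+\|G\|_B\big)\Big),$$
where $C$ depends only on $K,\alpha,m,\mathsf M$.

*Proof.* We have $B\subset L^\infty$ and $\|\delta_yf\|_m\lesssim|y|^\alpha\|f\|_B$. For a Schwartz kernel $\mathcal K$, integration by parts gives
$$[u\cdot\nabla,\mathcal K*]f(x)=\int\big(\nabla\mathcal K(x-y)\cdot(u(x)-u(y))+\mathcal K(x-y)\theta(y)\big)\big(f(y)-f(x)\big)dy .$$
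For $k\ge1$, the commutators of $D$ with $P_k$ and with $\nabla^2\Delta^{-1}P_k$ therefore map $B$ to $L^m$ with norm $O(2^{-k\alpha}A)$. The kernel representation of $P_k$ also gives
$$\|P_k(\mathsf M(\nabla w)X)-\mathsf M(\nabla w_k)X\|_m\lesssim2^{-k\alpha}A\|X\|_B .$$

Let $H^{(k)}=\mathsf M(\nabla^2\Delta^{-1}\ell_k)$, so that $\|H^{(k)}\|_m\lesssim2^{-k\alpha}$. Since $D\ell=-\theta$, we have in $L^m$
$$DH^{(k)}=-\mathsf M(\nabla w_k)+O(2^{-k\alpha}A),$$
$$DX_k=\mathsf M(\nabla w_k)X+G_k+O(2^{-k\alpha}A\|X\|_B).$$
The terms containing $\nabla w_k$ cancel in $D(X_k+H^{(k)}X)$. Bounding $H^{(k)}DX$ by $\|H^{(k)}\|_m\|DX\|_\infty$, we obtain
$$\|D(X_k+H^{(k)}X)\|_m\lesssim2^{-k\alpha}\big(A\|X\|_B+\|G\|_B\big).$$
Integrate using $\frac d{dt}\|f\|_m\le\|Df\|_m+\|\theta\|_\infty\|f\|_m$. The endpoint terms satisfy $\|H^{(k)}X\|_m\lesssim2^{-k\alpha}\|X\|_\infty$. Finally, $\|P_0X\|_m\lesssim\|X\|_m$. ∎

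## 6. Proof of Theorems 1 and 3

**Closing the bootstrap.** Take smooth data satisfying (2), and assume (B) with $T'\le T\le T_1$. Proposition 9 gives $\int\mathcal S\le CT^{1/2}$. Lemma 6(a) gives $\|U-U_0\|_2\le CT$. Interpolating with Proposition 8,
$$\|(h,w)-(h_0,w_0)\|_{H^{s_d}}\le CT^{1-s_d/s'}.$$
For small $T$, this strictly improves every condition in (B) except the one on $\omega$.

If $d=2$, then $\omega/\rho$ is transported and $\int\omega^2/\rho$ is conserved. Hence $\|\omega\|_{\mathcal V}\le C_*$, with $C_*$ independent of $R_1$.

If $d=3$, apply Lemma 10 with $X=\omega/\rho$ and $G=X\cdot\nabla v$. Since $H^{13/6}\subset B$, the bound $K$ is independent of $R_1$. Since $B$ is an algebra, $\|X\|_B+\|G\|_B\le C$. Also $\int A\le CT^{1/2}$. For small $T$, the equation for $X$ thus gives $\|X\|_{L^2\cap L^\infty}\le2\|X(0)\|_{L^2\cap L^\infty}$. The lemma yields
$$\|\omega\|_{\mathcal V}\le C_*+CT^{1/2},$$
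again with $C_*$ independent of $R_1$.

Choose $R_1=R+C_*+2$, and then $T$ small. By continuity, (B) holds up to time $T$, or as long as the smooth solution exists.

**Continuation.** The classical theory [M], applied to $U-U_0$, provides a smooth local solution. It continues while $U$ stays in a compact subset of $J\times\mathbb R^d$ and $\int\|\nabla U\|_\infty$ is finite. Moreover,
$$\|\nabla U(t)\|_{H^2}\lesssim\|\nabla U_0\|_{H^2}\exp\Big(C\int_0^t\|\nabla U\|_\infty\Big).$$
Since $\omega$ is bounded in $L^2\cap L^\infty$, the logarithmic inequality of [BKM] gives
$$\|\nabla U\|_\infty\lesssim\mathcal S+\log(e+\|\nabla U\|_{H^2}).$$
By Gronwall's lemma, the smooth solution exists on $[0,T]$.

**Existence.** Mollify the data, which preserves (2) and the range $J_0$. By Lemma 6(a), the corresponding solutions are bounded in $W^{1,9}_{\rm loc}([0,T]\times\mathbb R^d)$. As $9>d+1$, a subsequence converges locally uniformly, with weakly convergent derivatives. The limit solves (1), and by the chain rule it is an entropy solution. All the uniform bounds pass to the limit by weak lower semicontinuity.

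Interpolation gives continuity of $(h,w)$ in every Sobolev space below $H^{s'}$. For Theorem 1, run the argument with a slightly larger $s'$. When (6) holds, it passes to the limit and makes the frequency tails of $(a,\phi)$ small in $H^{s-1}$, uniformly in time. Then $(a,\phi)\in C_tH^{s-1}$, and hence $(h,w)\in C_tH^s$.

**Uniqueness and stability.** Let $U'$ be an entropy solution, and let $\eta\approx|U'-U|^2$ be its relative energy with respect to $U$. The relative entropy inequality [Da, Ch. 5] states that, for test functions $\zeta(x)\ge0$ and almost every $t$,
$$\int\zeta\eta(t)\le\int\zeta\eta(0)+C\int_0^t\!\!\int\big(|\nabla\zeta|+\zeta|\nabla U|\big)\eta .$$
It is usually stated for Lipschitz $U$. Its proof uses only the chain rule for $U$ and the admissibility of cut-off smooth functions of $U$ as test functions. Both hold here, because $U\in L^\infty\cap W^{1,9}_{\rm loc}$ and $U'$ is bounded.

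By approximation, take $\zeta=e^{-\varepsilon\langle x\rangle}$ with $\varepsilon\le1$, and put $y=\int\zeta\eta$. We follow Yudovich. Since $\|\nabla v\|_r\le Cr$ for $r\ge2$ and $\zeta\eta$ is bounded,
$$\int|\nabla v|\,\zeta\eta\le Cr\,y^{1-1/r}.$$
At each time choose $r=2+\log_+(1/y)$. This gives
$$y(t)\le y(0)+C\int_0^t\mathcal S\,y\,\big(2+\log_+(1/y)\big).$$
By Osgood's lemma, $y=0$ if $y(0)=0$, and $y\lesssim y(0)^\vartheta$ if $y(0)\lesssim1$. Letting $\varepsilon\to0$ completes the proof. ∎

## 7. Proof of Theorem 2

We combine Lemma 10 with the arguments of [C, BeC]. The patch is approximated by smoothing the Heaviside function, as in [R].

**Approximation.** Write $\mathcal O_0=\{\varphi_0>0\}$, where $\varphi_0\in C^{1,\alpha}$ equals $-1$ outside a compact set and $|\nabla\varphi_0|\ge c$ on $\{|\varphi_0|\le c\}$, for some $c>0$. Extend $f_0$ to $C^\alpha(\mathbb R^2)$ without increasing its supremum norm. Mollify $h_0,w_0,f_0,\varphi_0$.

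Let $\Theta_n$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1/n,\infty)$. Put
$$\omega_0^n=f_0^n\,\Theta_n(\varphi_0^n),\qquad v_0^n=v_0+\nabla^\perp\Delta^{-1}(\omega_0^n-\omega_0).$$
The $\omega_0^n$ have uniformly bounded supports and converge to $\omega_0$ in every $L^r$, $r<\infty$. Hence $v_0^n\to v_0$ uniformly, and (2) holds for large $n$. The smooth solutions therefore exist and satisfy (B) on $[0,T]$.

We drop the index $n$. Define $\varphi$ and $f$ by $D\varphi=0$ and $D(f/\rho)=0$, so that $\omega=f\,\Theta(\varphi)$. The divergence-free field $X=\nabla^\perp\varphi$ satisfies
$$DX=(X\cdot\nabla w-\theta X)+G,\qquad G=X\cdot\nabla v .$$

Assume for now that $h$ is uniformly bounded in $C^\alpha$. By Lemma 6(a), this is true when $\alpha\le2/3$. Put $V(t)=\int_0^t(\mathcal S+\|\nabla v\|_\infty)$. Integration along the flow gives
$$\|f\|_\infty\lesssim1,\qquad \|f\|_{C^\alpha}+\|X\|_\infty\lesssim e^{CV},\qquad |\nabla\varphi|\gtrsim e^{-CV}\ \text{ on }\{|\varphi|\le c/2\}.\tag{10}$$

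**Tangential regularity.** For $0<\alpha<1$,
$$\|P_kQ_{ij}(g,F)\|_\infty\lesssim2^{k(1-\alpha)}\|g\|_{C^\alpha}\|\nabla F\|_\infty .\tag{11}$$
To see this, use the first form in (3) for $S_kg$ and the second form for $g-S_kg$.

Since $X$ and $v$ are divergence free,
$$\operatorname{div}G=Q_{ij}(X^j,v^i),\qquad \operatorname{curl}G=X\cdot\nabla\omega+Q_{1j}(X^j,v^2)-Q_{2j}(X^j,v^1).$$
If $\Gamma$ is a primitive of $\Theta$, then $X\cdot\nabla\omega=\Theta(\varphi)X\cdot\nabla f=-Q_{12}(f,\Gamma(\varphi))$. Therefore (11) gives
$$\|G\|_{C^\alpha}\lesssim\|\nabla v\|_\infty\|X\|_{C^\alpha}+\|X\|_\infty\|f\|_{C^\alpha}.$$
Lemma 10 with $m=\infty$, together with (10) and Gronwall's lemma, yields
$$\|\nabla\varphi\|_{C^\alpha}\lesssim e^{CV}.\tag{12}$$

**The Lipschitz bound.** Up to a constant matrix times $\omega$, $\nabla v$ is the principal value convolution of $\omega$ with a kernel $\mathcal K$. This kernel is even, homogeneous of degree $-2$, and has mean zero on circles. It therefore has mean zero on half circles.

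Fix $x$ and $r_*\le1$. The region $|y-x|>r_*$ contributes $O(1+\log(1/r_*))$. In the remaining disc, replacing $f(y)$ by $f(x)$ costs $O(e^{CV}r_*^\alpha)$. Since
$$\Theta(\varphi)=\int\Theta'(\tau)\,\mathbf 1_{\{\varphi>\tau\}}\,d\tau,$$
it remains to integrate $\mathcal K(x-y)$ over the part of the disc where $\varphi>\tau$, for $0\le\tau\le c/2$.

If the level set $\{\varphi=\tau\}$ is empty, this integral vanishes. Otherwise let $\bar x$ be a point of that set nearest to $x$, and put $\delta=|x-\bar x|$. Circles about $x$ of radius less than $\delta$ contribute zero. If $|y-x|=r\ge\delta$, then (10) and (12) give
$$|\varphi(y)-\tau-\nabla\varphi(\bar x)\cdot(y-x)|\le|\nabla\varphi(\bar x)|\big(\delta+Ce^{CV}r^{1+\alpha}\big).$$
On that circle, $\{\varphi>\tau\}$ thus differs from a half circle by a set of angular measure $O(\delta/r+e^{CV}r^\alpha)$. Integration against $dr/r$ gives $O(1+e^{CV}r_*^\alpha)$.

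Choosing $r_*^\alpha=e^{-CV}$, we obtain $\|\nabla v\|_\infty\lesssim1+V$. Hence $V'\le\mathcal S+C(1+V)$. So $V$ and $\|\nabla v\|_\infty$ are bounded on $[0,T]$, uniformly in $n$.

**Conclusion.** First run this argument with $\min(\alpha,2/3)$ in place of $\alpha$. Proposition 8(i) then gives (6), so $h$ is bounded in $H^s\subset C^{s-1}$. We may now repeat the argument with the given $\alpha\le s-1$.

Pass to the limit as in Section 6. By uniqueness, the limit is the solution of Theorem 1. By (10), (12) and the transport equations, a subsequence of $(f^n,\varphi^n,\nabla\varphi^n)$ converges locally uniformly. The limit obeys the same bounds, so $\{\varphi(t)=0\}$ is a $C^{1,\alpha}$ curve and has measure zero. Off that curve, $\Theta_n(\varphi^n)\to\mathbf 1_{\{\varphi>0\}}$. Finally, $\varphi$ is transported by $u\in L^4_tW^{1,\infty}$, so $\{\varphi(t)>0\}=\mathcal O_t$. ∎

## 8. Proof of Corollary 4

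Since $H^\sigma\subset B^{\sigma-1}_{6,\infty}$, Theorem 3 applies with $m=6$ and $\alpha=\min(\sigma-1,2/3)$. For the smooth approximations, $A=1+\|\nabla U\|_\infty$ is bounded in $L^2(0,T)$. The classical energy estimate [BCD, Ch. 4] then bounds $U$ in $L^\infty H^s$.

It remains to bound $X=\omega/\rho$ in $H^\sigma$. We again integrate the acoustic velocity along trajectories.

Write $\{F,G\}=F\cdot\nabla G-G\cdot\nabla F$ and $\mathcal L=\partial_t+\{u,\cdot\}$, so that $\mathcal LX=0$. For fixed $k\ge6$, put $\xi=\nabla\Delta^{-1}\ell^{\rm hi}$. Since $D\ell=-\theta$,
$$\mathcal L\xi=-w^{\rm hi}+E,\qquad E=\sum_{l>k-5}[u\cdot\nabla,\nabla\Delta^{-1}P_l]\ell-\xi\cdot\nabla u .$$
Split $u$ at frequency $2^{l-5}$ in the $l$-th commutator. The kernel bound handles the low part, and the two terms from the high part are estimated separately. This bounds the commutator in $L^2$ by
$$C2^{-l(s+1)}\big(\|\nabla u\|_\infty\|\ell\|_{H^s}+\|u\|_{H^s}\|\nabla\ell\|_\infty\big).$$
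Thus $\|E\|_2\lesssim2^{-k(s+1)}A$. The corrector $\Xi^{(k)}=\{\xi,X\}$ satisfies
$$\|\Xi^{(k)}\|_2\le\|\xi\|_6\|\nabla X\|_3+\|\nabla\xi\|_2\|X\|_\infty\lesssim2^{-ks}\|X\|_{H^\sigma}.\tag{13}$$
By the Jacobi identity, $\mathcal L\Xi^{(k)}=\{E-w^{\rm hi},X\}$. The term $\{w^{\rm hi},X\}$ therefore cancels in the equation for $X-\Xi^{(k)}$:
$$\big(\partial_t+\{u^{\rm lo},\cdot\}\big)(X-\Xi^{(k)})=-\{v^{\rm hi}+E,X\}+\{u^{\rm hi},\Xi^{(k)}\}.\tag{14}$$

For any vector field $F$ we have
$$\|P_k\{F,X\}\|_2\lesssim2^k\|F\|_2\|X\|_{H^\sigma},\qquad \|P_k\{u^{\rm hi},F\}\|_2\lesssim A\|F\|_2,$$
$$\|P_k\{u^{\rm lo},F\}-u^{\rm lo}\cdot\nabla F_k\|_2\lesssim A\sum_{|l-k|\le5}\|F_l\|_2 .$$
The first two follow by moving the derivative off $F$. In the first, use $X\in L^\infty$, $\nabla X\in L^3$ and Bernstein's inequality from $L^{6/5}$ to $L^2$. The third is the usual commutator bound.

Since $\sigma<s$, (13) shows that, for a large fixed $k_*$,
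$$\mathcal F^2:=\|X\|_2^2+\sum_{k\ge k_*}2^{2k\sigma}\|P_k(X-\Xi^{(k)})\|_2^2\approx\|X\|_{H^\sigma}^2 .$$
Also $\sum_k2^{2k(\sigma+1)}\|v^{\rm hi}\|_2^2\lesssim\|\omega\|_{H^\sigma}^2\lesssim\mathcal F^2$. Apply $P_k$ to (14), take the $L^2$ energy estimate, and sum in $k$. This gives
$$\mathcal F'\lesssim A\mathcal F+\mathcal F^2 .$$
After decreasing $T$ in terms of the norms of the data, $\mathcal F$ is uniformly bounded. In the limit, $\omega\in L^\infty H^\sigma$. Since $\sigma+1>s$, interpolation gives $v\in C_tH^s$, and hence $U\in C_tH^s$. ∎
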